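\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,textwidth=15cm,textheight=22cm,top=1in,hcentering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\widetilde G}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Product frequencies, dilated sums and discrepancy]{Product Frequencies and the Almost Everywhere Size of Dilated Sums and Discrepancies}
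\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11K38; Secondary 11K06, 11J83, 42A61}
\keywords{Dilated sums, metric discrepancy, product frequencies, GCD sums, uniform distribution}

\begin{document}

\begin{abstract}
Let $(\lambda_n)$ be a strictly increasing sequence of positive integers, and let $f$ be a periodic function of bounded variation and mean zero. Using a product-frequency construction, we determine how large $\sum_{n\le N}f(\lambda_nx)$ can be for almost every $x$. The answer is an integral test. In particular, the bound $\sqrt{N\log N}\,(\log\log N)^{3/2+\eps}$ of Lewko and Radziwi\l\l{} fails for $\eps=0$.

We prove the same sharp bound for $N$ times the discrepancy of $(\lambda_nx)_{n\le N}$ when $\log\lambda_n$ is at most a power of $\log n$. For arbitrary sequences we obtain the discrepancy bound $\sqrt N(\log N)^{1+\eps}$. This lowers the exponent $3/2$ in Baker's theorem of 1981.
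\end{abstract}

\maketitle

\section{Introduction}

We study the rate of convergence in Weyl's metric theorem, both for a single test function and uniformly over intervals.

Let $m$ be Haar probability measure on $\T=\mathbb R/\Z$, and put $e(x)=e^{2\pi ix}$ and $\psi(x)=\{x\}-\frac12$. Throughout, a \emph{sequence} is a strictly increasing sequence $(\lambda_n)$ of positive integers. Its dilated sums and its discrepancy are
\[
 S_Nf(x)=\sum_{n\le N}f(\lambda_nx),\qquad
 D_N(x)=\sup_{0\le\alpha<\beta\le1}\Bigl|\frac1NS_N\one_{[\alpha,\beta)}(x)-(\beta-\alpha)\Bigr|.
\]
Koksma's inequality gives $\abs{S_Nf}\ll_f ND_N$ when $f$ has bounded variation and mean zero.

Weyl \cite{Weyl} proved that $D_N\to0$ a.e. Erd\H os and Koksma \cite{EK} and Cassels \cite{Cassels} obtained
\begin{equation}\label{eq:gamma}
 ND_N(x)=O\bigl(\sqrt N(\log N)^{\gamma+\eps}\bigr)\quad\text{a.e., for every }\eps>0,
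\end{equation}
with $\gamma=5/2$. Baker \cite{Baker} used the Carleson--Hunt theorem to reach $\gamma=3/2$. To our knowledge this exponent has not been improved since. For lacunary sequences the true order is $\sqrt{N\log\log N}$ \cite{Philipp}, and Erd\H os \cite{Erdos} expected a power of $\log\log N$ to suffice in general. Berkes and Philipp \cite{BP} disproved this. Their examples show that $\sum_{n\le N}\cos2\pi\lambda_nx$ need not be $O(\sqrt{N\log N\log\log N})$. Thus the best $\gamma$ was known to lie in $[1/2,3/2]$.

For a single function of bounded variation the gap was narrower. Aistleitner, Berkes and Seip \cite{ABS} proved
\begin{equation}\label{eq:beta}
 S_Nf(x)=O\bigl(\sqrt{N\log N}\,(\log\log N)^{b+\eps}\bigr)\quad\text{a.e.}
\end{equation}
with $b=5/2$, and Lewko and Radziwi\l\l{} \cite{LR} obtained $b=3/2$. This left open the optimal value of $b$, again between $1/2$ and $3/2$. Our first theorem settles this problem.

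\begin{theorem}[integral test for dilated sums]\label{thm:sums}
Let $\varphi$ be positive and non-decreasing. The estimate
\[
 S_Nf(x)=O\bigl(\sqrt N\,\varphi(N)\log\log N\bigr)\quad\text{a.e.}
\]
holds for every sequence and every $f$ of bounded variation and mean zero if and only if
\begin{equation}\label{eq:test}
 \sum_{N\ge1}\frac1{N\varphi(N)^2}<\infty.
\end{equation}
If \eqref{eq:test} fails, there is a sequence with $\log\lambda_n=O((\log n)^2)$ for which
\begin{equation}\label{eq:limsup}
 \limsup_{N\to\infty}\frac{\abs{S_N\psi(x)}}{\sqrt N\,\varphi(N)\log\log N}=\infty\quad\text{a.e.}
\end{equation}
\end{theorem}

The sufficiency of \eqref{eq:test} comes from \cite{LR}, and the new assertion is \eqref{eq:limsup}. The choice $\varphi(N)=\sqrt{\log N\log\log N}$ shows that $b=3/2$ is optimal in \eqref{eq:beta}. Our second theorem concerns the discrepancy.

\begin{theorem}[metric discrepancy]\label{thm:disc}
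Let $\varphi$ be positive and non-decreasing, and assume \eqref{eq:test}. For every sequence and a.e.\ $x$,
\begin{align}
 ND_N(x)&=O\bigl(\sqrt N\,\varphi(N)\log\log\lambda_{2N}\bigr),\label{eq:disc1}\\
 ND_N(x)&=O\bigl(\sqrt N\,\varphi(N)\sqrt{\log N}\,(\log\log N)^{3/2}\bigr).\label{eq:disc2}
\end{align}
In particular, \eqref{eq:gamma} holds with $\gamma=1$ for every sequence. It holds with $\gamma=1/2$ whenever $\log\log\lambda_n\le(\log n)^{o(1)}$.
\end{theorem}

Koksma's inequality, \eqref{eq:limsup} and \eqref{eq:disc1} give an exact answer for sequences of quasi-polynomial growth.

\begin{corollary}[integral test for the discrepancy]
Fix $A\ge2$, and let $\varphi$ be positive and non-decreasing. Then $ND_N=O(\sqrt N\,\varphi(N)\log\log N)$ a.e.\ for every sequence with $\log\lambda_n=O((\log n)^A)$ if and only if \eqref{eq:test} holds.
\end{corollary}

For sequences of unrestricted growth we do not determine the best exponent in \eqref{eq:gamma}. It now lies in $[1/2,1]$.

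The proof of Theorem~\ref{thm:sums} works with sets of products, as in the product-frequency method that Guo and Zhang \cite{GZ} used for Khintchin averages. They take subset products of multiplicatively independent labels as Fourier frequencies. Uniqueness of the products then allows an exact count of the coincidences created by multiplying by one more label. For Theorem~\ref{thm:sums} we use small prime powers as labels, which gives sets of the kind introduced by G\'al \cite{Gal}, and we attach a peaked exponential sum to each product. Rare peaks account for the factor $\varphi$, as in \cite{BP}, and the coincidences account for $\log\log N$. To obtain both factors at once we move the peak from the origin to a generic point, as is done in the theory of idempotent polynomials \cite{DLQ}.

For Theorem~\ref{thm:disc} we use a counting argument. Long products of labels with large prime factors are too numerous to fit among $N$ frequencies. From this we deduce that, outside a small set of $x$, the harmonics with a prime factor of intermediate size contribute almost nothing to the discrepancy, although they contribute to the Erd\H os--Tur\'an bound. Sorting harmonics by their prime factors follows Montgomery and Vaughan \cite{MV} and \cite{LR}. Splitting a set of frequencies along $p$-adic valuations is an idea from the work of Bourgain and Chang \cite{BC}.

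Section~\ref{sec:tools} lists the results we quote and reduces Theorem~\ref{thm:sums} to finite blocks. Section~\ref{sec:construction} constructs the blocks. Section~\ref{sec:products} proves the estimate for long products, and Section~\ref{sec:split} applies it to an arbitrary set of frequencies. Section~\ref{sec:disc} proves Theorem~\ref{thm:disc}.

\section{Maximal inequalities and block witnesses}\label{sec:tools}

We quote two maximal inequalities. The first is the Carleson--Hunt theorem \cite{Hunt}. The second is due to Lewko and Radziwi\l\l{} \cite{LR}; for $f=\psi$, without the maximum, it is G\'al's theorem \cite{Gal}.

\begin{theorem}[maximal inequalities]
For every sequence, every $N\ge16$, and every $f$ of bounded variation and mean zero,
\begin{align}
 \Bigl\|\max_{N'\le N}\Bigl|\sum_{n\le N'}e(\lambda_nx)\Bigr|\Bigr\|_2&\ll\sqrt N,\label{eq:CH}\\
 \Bigl\|\max_{N'\le N}\abs{S_{N'}f}\Bigr\|_2&\ll_f\sqrt N\log\log N.\label{eq:LR}
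\end{align}
\end{theorem}

We also use Vaaler's approximation \cite{Vaaler}. For every $N$ there are coefficients $c_h=\overline{c_{-h}}$ with $\abs{c_h}\le1/\abs h$ such that, for all $t$,
\begin{equation}\label{eq:vaaler}
 \Bigl|\psi(t)-\sum_{1\le\abs h\le N}c_he(ht)\Bigr|
 \le\frac1{2N+2}\sum_{\abs h\le N}\Bigl(1-\frac{\abs h}{N+1}\Bigr)e(ht).
\end{equation}
Finally, the upper bound sieve \cite{HR} gives, for $Y\ge2$ and $H\ge Y^4$,
\begin{equation}\label{eq:sieve}
 \#\{h\le2H:h\text{ has no prime factor in }[Y,\sqrt H]\}\ll\frac{H\log Y}{\log H}.
\end{equation}

For a finite set $S$ of positive integers, write $\Psi_S(x)=\sum_{n\in S}\psi(nx)$.

\begin{proposition}[block witness]\label{prop:witness}
Suppose that there is $c>0$ with the following property. Whenever $N\ge1/c$ and $N^{-1/10}\le\delta\le c$, there is a set of integers $S\subset[1,N^2]$ with $cN\le\#S\le N$ and
\begin{equation}\label{eq:block}
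 m\bigl\{\abs{\Psi_S}>c\sqrt{N/\delta}\,\log\log N\bigr\}\ge c\delta.
\end{equation}
If \eqref{eq:test} fails, then \eqref{eq:limsup} holds for a sequence with $\log\lambda_n=O((\log n)^2)$.
\end{proposition}

\begin{proof}
Since $\sum_j\varphi(2^j)^{-2}=\infty$, we can choose $\delta_j>0$ with $\sum_j\delta_j=\infty$ and $\delta_j\varphi(2^{j+1})^2\to0$. In particular $\delta_j\to0$. The series still diverges over $J=\{j:\delta_j\ge j^{-2}\}$.

For $j\ge j_0$, with $j_0$ large, take the set $S_j$ given by $N=2^j$ and $\delta=\max(\delta_j,j^{-2})$. The function $\Psi_{S_j}$ is linear between its jumps, and there are at most $2^{3j}$ jumps. So the set in \eqref{eq:block} is a union of $O(2^{3j})$ intervals. It therefore contains a union $X_j$ of dyadic intervals of length $2^{-4j}$ with $m(X_j)\ge c\delta_j/2$.

Put $M_{j_0}=1$ and $M_{j+1}=2^{4j}M_j$. Let $(\lambda_n)$ enumerate the union of the blocks $M_jS_j\subset[M_j,M_{j+1})$. The $j$th block ends at an index $N_j\in[c2^j,2^{j+1}]$. Since $\log M_j\ll j^2$, the growth condition holds.

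The events $\{M_jx\}\in X_j$ depend on disjoint sets of binary digits of $x$, so they are independent. By the Borel--Cantelli lemma, for a.e.\ $x$ they occur for infinitely many $j\in J$. For such $j$, one of $\abs{S_{N_{j-1}}\psi(x)}$ and $\abs{S_{N_j}\psi(x)}$ exceeds $\frac c2\sqrt{2^j/\delta_j}\log\log2^j$. As $\delta_j^{-1/2}/\varphi(2^{j+1})\to\infty$, this gives \eqref{eq:limsup}.
\end{proof}

\section{The product-frequency construction}\label{sec:construction}

\begin{proposition}[peaked product frequencies]\label{prop:construction}
The hypothesis of Proposition~\ref{prop:witness} holds.
\end{proposition}

\begin{proof}
Let $N$ be large and $\delta$ small, with $\delta\ge N^{-1/10}$. Let $y$ be a power of two with $y\le(\log N)^{1/3}<2y$. Our labels are the numbers $p^{2^i}$ with $p\le y$ prime and $2^i<y$. Their subset products are distinct and form the set
\[
 \Omega_0=\Bigl\{\prod_{p\le y}p^{v_p}:0\le v_p<y\Bigr\}.
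\]
With $P=\prod_{p\le y}p\le4^y$, we have $\max\Omega_0\le P^y=N^{o(1)}$. Put
\[
 B=\Bigl\lfloor\tfrac12\sqrt{N/\delta}\Bigr\rfloor,\qquad
 \Omega=\bigl\{\omega(1+iP):\omega\in\Omega_0,\ 0\le i<\lfloor\delta B/\#\Omega_0\rfloor\bigr\}.
\]
The listed products are distinct. Thus $D=\#\Omega$ lies in $[\delta B/2,\delta B]$. Moreover $N\ll DB\le N/4$ and $\max\Omega\le N^{1/2+o(1)}$.

An integer $h\le y$ has at most $\log_2y\le y/2$ prime factors, counted with multiplicity. Each exponent $v_p$ is uniformly distributed on $\{0,\dots,y-1\}$, so
\begin{equation}\label{eq:invariance}
 \#\{\omega\in\Omega:h\omega\in\Omega\}\ge D/2\qquad(1\le h\le y).
\end{equation}

Let $Q=4B\max\Omega$. For $h\in\Z$, $\omega,\omega'\in\Omega$ and $\abs l,\abs{l'}<B$, we have
\begin{equation}\label{eq:forced}
 h\omega(Q+l)=\omega'(Q+l')\quad\Longleftrightarrow\quad h\omega=\omega'\text{ and }l=l'.
\end{equation}
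Indeed, the left side reads $(h\omega-\omega')(Q+l)=\omega'(l'-l)$, and $\abs{\omega'(l'-l)}<Q+l$.

We next place the peaks. Let $\Phi(t)=\sum_{\abs l<B}k_le(lt)$, where $k_l=1-\abs l/B$, be the Fej\'er kernel. Then $0\le\Phi\le B$ and $\int\Phi=1$. For $\omega\ne\omega'$, the map $(x,\xi)\mapsto(\omega x-\xi,\omega'x-\xi)$ preserves Haar measure on $\T^2$. We can therefore fix $\xi$ such that the functions $\Phi_\omega(x)=\Phi(\omega x-\xi)$ satisfy
\begin{equation}\label{eq:disjoint}
 \sum_{\omega\ne\omega'}\int\Phi_\omega\Phi_{\omega'}\,dm\le D^2.
\end{equation}
Sort the integers $\abs l<B$ according to the quadrant containing $e(l\xi)$. Since $\sum k_l=B$, one class $\cL$ has $\sum_{l\in\cL}k_l\ge B/4$. Then $\#\cL\ge B/4$ and $\abs{\sum_{l\in\cL}k_le(l\xi)}\ge B/6$. Define
\[
 S=\{\omega(Q+l):\omega\in\Omega,\ l\in\cL\},\qquad
 g(x)=\sum_{\omega\in\Omega}e(Q\omega x)\Phi_\omega(x).
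\]
By \eqref{eq:forced}, $N\ll\#S\le N$. Also $\max S\le5B(\max\Omega)^2\le N^2$.

The Fourier coefficient of $g$ at $\omega(Q+l)$ is $k_le(-l\xi)$, and that of $\psi$ at $h\ne0$ is $-1/(2\pi ih)$. By \eqref{eq:forced} and \eqref{eq:invariance},
\[
 \abs{\langle\Psi_S,g\rangle}
 =\frac1{2\pi}\Bigl|\sum_{l\in\cL}k_le(l\xi)\Bigr|\sum_{h\ge1}\frac{\#\{\omega\in\Omega:h\omega\in\Omega\}}h
 \ge3c_1N\log\log N
\]
for an absolute constant $c_1>0$.

Put $W=\sum_\omega\Phi_\omega\ge\abs g$ and $W_1=\max_\omega\Phi_\omega$. Then
\[
 (W-W_1)^2\le W^2-WW_1\le W^2-\sum_\omega\Phi_\omega^2,
\]
so \eqref{eq:disjoint} gives $\norm{W-W_1}_2\le D\le\sqrt{\delta N}$. By \eqref{eq:LR}, $\norm{\Psi_S}_2\ll\sqrt N\log\log N$. If $\delta$ is below a suitable absolute constant, it follows that
\[
 \int\abs{\Psi_S}W_1\,dm\ge2c_1N\log\log N.
\]
Let $X=\{\abs{\Psi_S}>c_1B\log\log N\}$. Since $\int W_1\le D$, the complement of $X$ contributes at most $c_1N\log\log N$. Since $W_1\le B$,
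\[
 c_1N\log\log N\le B\norm{\Psi_S}_2\,m(X)^{1/2}.
\]
Hence $m(X)\gg N/B^2\ge\delta$, which is \eqref{eq:block}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
If \eqref{eq:test} fails, apply Propositions~\ref{prop:witness} and~\ref{prop:construction}. Suppose that it holds. By \eqref{eq:LR}, the set where $\max_{N\le2^j}\abs{S_Nf}>2^{j/2}\varphi(2^{j-1})\log j$ has measure $O(\varphi(2^{j-1})^{-2})$. These measures are summable, and the Borel--Cantelli lemma gives the upper bound.
\end{proof}

\section{Long products of labels}\label{sec:products}

In this section and the next, $N$ exceeds a large absolute constant, $M\ge N$, and all implied constants are absolute. Put $L=\log N$, and let $Y$ be either of the numbers
\[
 Y_1=(\log M)^{10^4},\qquad Y_2=\exp\bigl(10^4\sqrt{L\log L}\bigr).
\]
In both cases $Y\ge L^{10^4}$. We also fix
\[
 \eps=L^{-40},\qquad K=\eps^{-4},\qquad \eta=Y^{-1/10}.
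\]

Call non-negative weights $(w_h)_{1\le h\le2N}$ \emph{diffuse} if
\[
 \sum_hw_h\le1,\qquad \sum_{h\mid s}w_h\le\frac{\log_2s}Y\quad(s\ge1).
\]
The second condition holds if there is a set of primes $\ell\ge Y$ such that each $h$ in the support is divisible by one of them, and the multiples of each $\ell$ have total weight at most $1/\ell$.

\begin{lemma}[diffuse dilations]\label{lem:diffuse}
Let $(w_h)$ be diffuse, and let the functions $u_h$ on $\T$ have mean zero and total variation $O(M^2)$. Then
\[
 \Bigl\|\sum_hw_hu_h(hx)\Bigr\|_2^2\ll\frac{\log M}Y\sum_hw_h\norm{u_h}_2^2+M^{-2}.
\]
\end{lemma}

\begin{proof}
Since $\widehat u_h(n)\ll M^2/\abs n$, the frequencies $\abs n>M^6$ contribute $O(M^{-1})$ to the norm. After removing them, the coefficient of the sum at $s$ is $\sum_{h\mid s}w_h\widehat u_h(s/h)$, and it vanishes unless $0<\abs s\le2M^7$. By the Cauchy--Schwarz inequality, its squared modulus is $\ll Y^{-1}\log M\sum_{h\mid s}w_h\abs{\widehat u_h(s/h)}^2$. Sum over $s$.
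\end{proof}

Now fix an integer $H$ with $Y^4\le H\le N$. Let $\cP$ be the set of primes in $[Y,\sqrt H]$. The labels are the elements of
\[
 \cH=\{h\in(H,2H]\cap\Z:h\text{ has a prime factor in }\cP\}.
\]
Fix complex numbers $c_h$ with $\abs{c_h}\le1/H$, and put
\[
 AG(x,a)=\sum_{h\in\cH}c_hG(hx)e(ha)\qquad(x,a\in\T).
\]
For $p\in\cP$, let $A_pG$ be $p$ times the part of this sum in which $p$ is the least element of $\cP$ dividing $h$. Thus $A=\sum_pp^{-1}A_p$. The coefficients of $A$ and of $A_p$ have $\ell^1$-norm at most $2$, so
\begin{equation}\label{eq:trivial}
 \bigl\|\sup_a\abs{AG}\bigr\|_r\le2\norm G_r,\qquad
 \bigl\|\sup_a\abs{A_pG}\bigr\|_r\le2\norm G_r\qquad(r=1,2).
\end{equation}

A set $S\subset\Z$ is \emph{admissible} if $\#S\le N$ and its diameter is at most $M$. Put
\[
 G_S(x)=N^{-1/2}\sum_{n\in S}e(nx),\qquad \sigma(S)=\norm{G_S}_2^2=\#S/N.
\]
For $n_0\in\Z$ and $q\ge1$ we have
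\begin{equation}\label{eq:affine}
 AG_{n_0+qS}(x,a)=AG_S(qx,a+n_0x),
\end{equation}
and the same holds for $A_p$. So estimates that hold for all $a$, outside a set of $x$ of given measure, are unaffected by such a change of $S$.

Let $E_qu(x)=q^{-1}\sum_{j<q}u(x+j/q)$. For $G=G_S$, let $G_r$ be the part of $G$ with frequencies congruent to $r$ modulo $q$. Then $E_q\abs G^2=\sum_r\abs{G_r}^2$. The \emph{$q$-truncations} of $G$ and $G_r$ are
\[
 \tG=G\one_Z,\qquad\tG_r=G_r\one_Z,\qquad\text{where }Z=\{E_q\abs G^2\le K\}.
\]
The set $Z$ has period $1/q$. Both $\abs{G-\tG}$ and $\max_r\abs{G_r-\tG_r}$ have integral at most
\[
 \int_{\T\setminus Z}(E_q\abs G^2)^{1/2}\,dm\le K^{-1/2}\sigma(S)=\eps^2\sigma(S).
\]
By Markov's inequality, for each fixed $p$, outside a set of measure $O(\eps\sigma(S))$ we have
\begin{equation}\label{eq:trunc}
 \abs{AG-A\tG}+\abs{A_pG-A_p\tG}+\max_r\abs{AG_r-A\tG_r}\le\eps\quad\text{for all }a.
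\end{equation}

\begin{definition}[spread sets]
Let $p\in\cP$. An admissible set $S$ is \emph{$(q,d)$-spread} in either of two cases.
\begin{enumerate}
\item[(i)] $d=1$, $q$ is a power of $p$, and no element of $S$ is divisible by $q$.
\item[(ii)] $d=q=p$, and each class modulo $p$ contains at most $\eta N$ elements of $S$.
\end{enumerate}
\end{definition}

\begin{proposition}[long-product estimate]\label{prop:core}
Let $S$ be $(q,d)$-spread, let $\sigma\ge\sigma(S)$, and let $\tG$ be the $q$-truncation of $G=G_S$. Put
\[
 \kappa(h,h')=\bigl\|E_q\bigl(\tG(h\,\cdot)\overline{\tG(h'\cdot)}\bigr)\bigr\|_2^2.
\]
Then
\[
 \sum_{\substack{h,h'\in\cH,\ p\nmid hh'\\h\equiv h'\ (\mathrm{mod}\ d)}}\kappa(h,h')\ll\eps^{18}K\sigma\frac{H^2}d.
\]
\end{proposition}

\begin{proof}
We may assume $S\ne\varnothing$, so that $\sigma\ge1/N$. On the probability space $\T\times(q^{-1}\Z/\Z)$ put
\[
 \Gamma(x,t)=\tG(x+t)\overline{\tG(x)},\qquad V_h\Gamma(x,t)=\Gamma(hx,ht).
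\]
For $p\nmid h$, the operators $V_h$ are isometries of $L^2$, and $V_hV_{h'}=V_{hh'}$. Expanding the definitions gives
\[
 \kappa(h,h')=\langle V_h\Gamma,V_{h'}\Gamma\rangle,\qquad
 \norm\Gamma_2^2=\int\abs\tG^2E_q\abs\tG^2\,dm\le K\sigma.
\]

Fix a class modulo $d$. Let $w_h=d/(2H)$ if $h\in\cH$ lies in this class and $p\nmid h$, and let $w_h=0$ otherwise. For $\ell\in\cP\setminus\{p\}$ we have $d\ell\le H$, so the multiples of $\ell$ have weight at most $1/\ell$. Hence $(w_h)$ is diffuse. Let $R=\sum_hw_hV_h$. It suffices to prove
\begin{equation}\label{eq:goal}
 \norm{R\Gamma}_2^2\ll\eps^{18}K\sigma,
\end{equation}
since we may then sum over the $d$ classes.

For $k\ge1$, write $R^k=\sum_sw^{(k)}_sV_s$, where $w^{(k)}_s=\sum_{h_1\cdots h_k=s}w_{h_1}\cdots w_{h_k}$. We claim that
\begin{equation}\label{eq:diagonal}
 N^{-2}\sum_{s,s'}w^{(k)}_sw^{(k)}_{s'}\,\#\{(n,n')\in S^2:sn\equiv s'n'\ (\mathrm{mod}\ q)\}\le\eta\sigma.
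\end{equation}
In case (i), fix $n,n',s'$ and all factors of $s$ except $h_1$. As $q\nmid n$, the congruence confines $h_1$ to at most one class modulo $p$. Such a class has weight at most $1/p\le\eta$. In case (ii) we have $s\equiv s'\not\equiv0$ modulo $p$. So $n\equiv n'$, and there are at most $\eta N\#S$ such pairs. This proves \eqref{eq:diagonal}.

\smallskip\noindent\emph{The case $Y=Y_1$.} The mean of $\Gamma$ in $x$ is
\[
 \Gamma_0(t)=\sum_{r\bmod q}\norm{\tG_r}_2^2\,e(rt).
\]
Since $\norm{\tG_r}_2\le\norm{G_r}_2$, the bound \eqref{eq:diagonal} with $k=1$ gives $\norm{R\Gamma_0}_2^2\le\eta\sigma$. The trigonometric polynomial $G(x+t)\overline{G(x)}$ has degree at most $M$ and modulus at most $N$. The set $Z$ has at most $2M$ boundary points. By Bernstein's inequality, $\Gamma(\cdot,t)$ has variation $O(MN)$. Apply Lemma~\ref{lem:diffuse} to $u_h=\Gamma(\cdot,ht)-\Gamma_0(ht)$ and average over $t$. We obtain
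\[
 \norm{R\Gamma}_2^2\ll\eta\sigma+\frac{\log M}{Y_1}K\sigma+M^{-2},
\]
which implies \eqref{eq:goal}.

\smallskip\noindent\emph{The case $Y=Y_2$.} Take $k=\lceil6L/\log Y\rceil\le7L/\log Y$. Every factor in a representation $s=h_1\cdots h_k$ divides $s$, and $\log_2s\le k\log_2(2N)\le Y^{1/2}$. By diffuseness,
\begin{equation}\label{eq:unique}
 w^{(k)}_s\le Y^{-k/2}\le N^{-3}\quad\text{for all }s.
\end{equation}
The factor $\one_Z(sx)\one_Z(s'x)$ has period $1/q$, so it can be taken outside $E_q$. Removing the truncation can thus only increase $\kappa(s,s')$, and
\[
 \kappa(s,s')\le N^{-2}\#\{(n_1,\dots,n_4)\in S^4:sn_1-s'n_2=sn_3-s'n_4\equiv0\ (\mathrm{mod}\ q)\}.
\]
If $n_1=n_3$, then $n_2=n_4$, and these solutions are counted by \eqref{eq:diagonal}. If $n_1\ne n_3$, then the quadruple and $s'$ determine $s$. By \eqref{eq:unique},
\[
 \norm{R^k\Gamma}_2^2\le\eta\sigma+N^{-2}(\#S)^4N^{-3}\le2\eta\sigma.
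\]

We return from $k$ labels to one. The function $h/h'\mapsto\kappa(h,h')$ is well defined and positive definite on the group of ratios of positive integers prime to $p$. By Bochner's theorem there is a positive measure $\nu$ on the dual group with
\[
 \norm{R^i\Gamma}_2^2=\int\Bigl|\sum_hw_h\chi(h)\Bigr|^{2i}d\nu(\chi)\qquad(i\ge0).
\]
H\"older's inequality now gives
\[
 \norm{R\Gamma}_2^2\le(K\sigma)^{1-1/k}(2\eta\sigma)^{1/k}
 \le2K\sigma\exp\Bigl(-\frac{(\log Y_2)^2}{70L}\Bigr).
\]
Since $(\log Y_2)^2=10^8L\log L$, this implies \eqref{eq:goal}.
\end{proof}

The estimate prevents a spread set from sharing a peak with a sum whose modulus is periodic.

\begin{corollary}[separation of peaks]\label{cor:peaks}
Let $S$ be $(q,d)$-spread and let $\sigma\ge\sigma(S)$. Let $U(x,a)=\sum_{H<h\le2H}u_h(x)e(ha)$, where the $u_h$ are bounded functions with values in a finite-dimensional Hilbert space. Write
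\[
 \abs{U(x,a)}^2=\sum_jW_j(x)e(ja).
\]
Assume that each $W_j$ has period $1/q$, that $W_j=0$ unless $d\mid j$, and that $\norm{W_j}_2\ll(d/H)\sqrt{K\sigma}$. Then, outside a set of measure $O(\eps\sigma)$,
\[
 \min(\abs U,\abs{AG_S})\le3\eps\quad\text{for all }a.
\]
\end{corollary}

\begin{proof}
Let $V(x,a)=\sum_{h\in\cH,\,p\nmid h}c_h\tG(hx)e(ha)$. The function $\sup_a\abs{A\tG-V}$ has $L^2$-norm at most $2\sqrt\sigma/p$. Together with \eqref{eq:trunc}, this shows that $\sup_a\abs{AG_S-V}\le2\eps$ outside a set of measure $O(\eps\sigma)$.

As a function of $a$, the product $UV$ has at most $2H$ frequencies. Hence
\begin{equation}\label{eq:sup}
 \sup_a\abs{UV}^2\le2H\int_\T\abs U^2\abs V^2\,da.
\end{equation}
Integrate in $x$ and use the periodicity of $W_j$. With sums over the $O(H^2/d)$ pairs in Proposition~\ref{prop:core}, we get
\begin{align*}
 \int\sup_a\abs{UV}^2dm
 &\le\frac2H\sum_{h,h'}\Bigl|\int W_{h'-h}(x)\tG(hx)\overline{\tG(h'x)}\,dm(x)\Bigr|\\
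 &\ll\frac d{H^2}\sqrt{K\sigma}\sum_{h,h'}\kappa(h,h')^{1/2}\ll\eps^9K\sigma=\eps^5\sigma.
\end{align*}
So $\sup_a\abs{UV}\le\eps^2$ outside a set of measure $O(\eps\sigma)$.
\end{proof}

\section{Splitting along residue classes}\label{sec:split}

We now break an arbitrary admissible set into pieces that are nearly spread for every prime. Each step must pass to a maximum over the pieces, with no multiplicative loss.

\begin{definition}[splittings and terminal sets]
Let $S$ be admissible, $p\in\cP$, $n_0\in\Z$, and $q=p^v$ with $v\ge0$. The \emph{outer part} of $S$ is $S\setminus(n_0+q\Z)$. Divide the rest of $S$ into classes modulo $pq$. A class is \emph{heavy} if it has more than $\eta N$ elements. The union of the other classes is the \emph{light part}. The outer part, the light part and the heavy classes are the \emph{parts} of this \emph{$p$-splitting}.

The set $S$ is \emph{terminal} if, for every $p\in\cP$, it has a $p$-splitting whose light part has at least $(1-L^{-28})\#S$ elements.
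\end{definition}

\begin{lemma}[one splitting]\label{lem:split}
For every $p$-splitting of an admissible set $S$, outside a set of measure $O(\eps\sigma(S))$,
\[
 \abs{AG_S}\le\max_{S'}\abs{AG_{S'}}+O(\eps)\quad\text{for all }a,
\]
where $S'$ runs over the parts.
\end{lemma}

\begin{proof}
Put $\sigma=\sigma(S)$. The pointwise inequalities below hold for all $a$, outside sets of measure $O(\eps\sigma)$. By \eqref{eq:affine} we may take $n_0=0$.

We first separate the outer part $S_{\rm out}$, which is $(q,1)$-spread. Let $G=G_{S\cap q\Z}$. Its $q$-truncation has period $1/q$ and satisfies $\abs\tG^2\le K$. Thus each product $\tG(hx)\overline{\tG(h'x)}$ has period $1/q$ and $L^2$-norm at most $\sqrt{K\sigma}$. Corollary~\ref{cor:peaks} applies to $U=A\tG$. With \eqref{eq:trunc} it gives
\[
 \abs{AG_S}\le\max\bigl(\abs{AG_{S\cap q\Z}},\abs{AG_{S_{\rm out}}}\bigr)+O(\eps).
\]

By \eqref{eq:affine}, it remains to treat the case $q=1$. The light part $S_{\rm light}$ is then $(p,p)$-spread. Let $G=\sum_rG_r$ now be the sum over the heavy classes, of which there are at most $1/\eta$, and take $p$-truncations. We have
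\begin{equation}\label{eq:eigen}
 \tG_r(x+1/p)=e(r/p)\tG_r(x),\qquad\sum_r\abs{\tG_r}^2\le K.
\end{equation}
For $h\in\cH$, let $u_h(x)$ be the vector with coordinates $\sqrt p\,c_h\tG_r(hx)\one_{h\equiv s}$, indexed by the heavy classes $r$ and the residues $s$ modulo $p$. Put $u_h=0$ for other $h$. By the Cauchy--Schwarz inequality in $s$, the resulting sum $U$ satisfies $\abs U\ge\max_r\abs{A\tG_r}$. The inner product $\langle u_h,u_{h'}\rangle$ vanishes unless $h\equiv h'$ modulo $p$. In that case \eqref{eq:eigen} shows that it has period $1/p$ and $L^2$-norm at most $pH^{-2}\sqrt{K\sigma}$. Corollary~\ref{cor:peaks} gives
\begin{equation}\label{eq:heavylight}
 \min\bigl(\max_r\abs{A\tG_r},\abs{AG_{S_{\rm light}}}\bigr)\le3\eps.
\end{equation}

Finally, let $r\ne r'$ be heavy. As in \eqref{eq:sup}, $\int\sup_a\abs{A\tG_r\,A\tG_{r'}}^2dm$ is at most
\[
 \frac2{H^3}\sum_{\substack{h_1,\dots,h_4\in\cH\\h_1+h_2=h_3+h_4}}
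 \Bigl|\int\tG_r(h_1x)\tG_{r'}(h_2x)\overline{\tG_r(h_3x)\tG_{r'}(h_4x)}\,dm(x)\Bigr|.
\]
Translation by $1/p$ multiplies the integrand by $e((r-r')(h_1-h_3)/p)$. So only the $O(H^3/p)$ quadruples with $p\mid h_1-h_3$ contribute. Each integral is at most $K\sigma$, by H\"older's inequality. The set where $\sup_a\abs{A\tG_r\,A\tG_{r'}}>(\eps\eta)^2$ for some pair therefore has measure
\[
 \ll\eta^{-2}(\eps\eta)^{-4}K\sigma/p\le Y^{-2/5}\eps^{-8}\sigma\le\eps\sigma.
\]
Outside this set, for each $a$, at most one $\abs{A\tG_r}$ exceeds $\eps\eta$. Hence $\abs{A\tG}\le\max_r\abs{A\tG_r}+\eps$. Combine this with \eqref{eq:heavylight} and \eqref{eq:trunc}.
\end{proof}

\begin{lemma}[terminal sets]\label{lem:terminal}
If $S$ is terminal, then
\[
 m\bigl\{\sup_a\abs{AG_S}>L^{-4}\bigr\}\ll L^{-4}\sigma(S).
\]
\end{lemma}

\begin{proof}
Put $\sigma=\sigma(S)$. Fix $p\in\cP$, and let $S'$ be the light part given by the definition. We claim that, outside a set of measure $O(\eps\sigma)$,
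\[
 \min(\abs{A_pG_{S'}},\abs{AG_{S'}})\le4\eps\quad\text{for all }a.
\]
By \eqref{eq:affine}, we may assume for this purpose that $S'$ is $(p,p)$-spread. Let $U=A_p\tG$, where $\tG$ is the $1$-truncation of $G_{S'}$. This sum has at most $2H/p$ terms. All have $p\mid h$ and coefficients of modulus at most $p/H$. So Corollary~\ref{cor:peaks} applies, and \eqref{eq:trunc} gives the claim.

Let $X_p$ be the set of $x$ for which $\abs{A_pG_S}$ and $\abs{AG_S}$ both exceed $L^{-5}$ at some common $a$. Apply the claim to $S'$, and apply \eqref{eq:trivial} to $S\setminus S'$, which has $\sigma(S\setminus S')\le L^{-28}\sigma$. This gives $m(X_p)\ll L^{-18}\sigma$.

Recall that $A=\sum_pp^{-1}A_p$, and note that $\sum_{p\in\cP}1/p\le L/2$. If $\abs{AG_S(x,a)}>L^{-4}$, the primes with $\abs{A_pG_S(x,a)}\le L^{-5}$ contribute at most $L^{-4}/2$. Therefore
\[
 \sum_{p\in\cP}\frac1p\one_{X_p}(x)\sup_a\abs{A_pG_S(x,a)}>\frac{L^{-4}}2.
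\]
By \eqref{eq:trivial} and the Cauchy--Schwarz inequality, the left side has integral $O(L^{-8}\sigma)$. Markov's inequality finishes the proof.
\end{proof}

\begin{theorem}[cancellation among harmonics]\label{thm:harmonics}
For every admissible set $S$,
\[
 m\bigl\{\sup_a\abs{AG_S}>2L^{-4}\bigr\}\ll L^{-4}\sigma(S).
\]
\end{theorem}

\begin{proof}
Sets with at most $\eta N$ elements are terminal, as one sees by taking $q=1$. This includes singletons, since $Y\le N$.

Suppose that $S$ is not terminal, and choose a prime $p$ for which the defining condition fails. Since $\#S\ge2$, there is a largest power $q$ of $p$ such that some class $n_0+q\Z$ contains more than half of $S$. In this splitting, the outer part and each heavy class have at most $\#S/2$ elements. By the choice of $p$, the light part has fewer than $(1-L^{-28})\#S$ elements.

Repeat the procedure on each non-terminal part. It stops after $O(L^{29})$ generations. The sets in one generation are disjoint, so their values of $\sigma$ add up to at most $\sigma(S)$. By Lemma~\ref{lem:split}, outside a set of measure $O(L^{29}\eps\sigma(S))$,
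\[
 \sup_a\abs{AG_S}\le\max_{S'}\sup_a\abs{AG_{S'}}+O(L^{29}\eps),
\]
where $S'$ runs over a partition of $S$ into terminal sets. Now use $L^{29}\eps=L^{-11}$ and sum the bound of Lemma~\ref{lem:terminal} over $S'$.
\end{proof}

\section{Discrepancy bounds}\label{sec:disc}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $N=2^j$ be large, let $M=\lambda_N\ge N$, and let $Y$ be $Y_1$ or $Y_2$. Put
\[
 \Delta(x)=N^{-1/2}\max_{N'\le N}N'D_{N'}(x),\qquad
 G^*(x)=\max_{N'\le N}\abs{G_{\{\lambda_1,\dots,\lambda_{N'}\}}(x)}.
\]
By \eqref{eq:CH}, $\norm{G^*}_2\ll1$.

For each power of two $H$ with $Y^4\le H\le N/2$, form the set $\cH$ and the operator $A$ of Section~\ref{sec:products}, using the coefficients $c_h$ from \eqref{eq:vaaler}. Let $\cB$ be the set of positive integers $h\le N$ that belong to none of these sets $\cH$. By \eqref{eq:sieve},
\begin{equation}\label{eq:bad}
 \sum_{h\in\cB}\frac1h\ll\log Y\log L.
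\end{equation}

Apply Theorem~\ref{thm:harmonics} for each $H$ and each set $\{\lambda_n:n\in I\}$, where $I$ is a dyadic subinterval of $(0,N]$. At each of the $j+1$ dyadic levels the values of $\sigma$ add up to $1$. So the exceptional sets have total measure $O(j^2L^{-4})=O(j^{-2})$. Every initial segment is a disjoint union of at most $j+1$ dyadic intervals. Hence, outside the exceptional sets,
\[
 \sum_H\max_{N'\le N}\sup_a\abs{AG_{\{\lambda_1,\dots,\lambda_{N'}\}}(x,a)}\ll j^2L^{-4}\ll1.
\]
On $\T$ we have $\one_{[\alpha,\beta)}(t)-(\beta-\alpha)=\psi(t-\beta)-\psi(t-\alpha)$. It follows from \eqref{eq:vaaler} that, outside a set of measure $O(j^{-2})$,
\begin{equation}\label{eq:reduced}
 \Delta(x)\ll1+\frac1N\sum_{h\le N}G^*(hx)+\sum_{h\in\cB}\frac{G^*(hx)}h.
\end{equation}

Put $\varphi_j=\varphi(2^{j-1})$. By \eqref{eq:test}, $\sum_j\varphi_j^{-2}<\infty$. By monotonicity, $\varphi_j\gg\sqrt j$.

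First take $Y=Y_2$. By \eqref{eq:bad}, the right side of \eqref{eq:reduced} has $L^2$-norm $O(\sqrt L(\log L)^{3/2})$. Chebyshev's inequality and the Borel--Cantelli lemma show that, for a.e.\ $x$ and all large $j$,
\[
 \Delta(x)\ll\varphi_j\sqrt L(\log L)^{3/2}.
\]
Applied to the indices in $(2^{j-1},2^j]$, this is \eqref{eq:disc2}.

Next take $Y=Y_1$. Let $\cB'$ consist of the $h\in\cB$ that have a prime factor at least $Y$. By Mertens' theorem,
\[
 \sum_{h\in\cB\setminus\cB'}\frac1h\le\prod_{p<Y}\Bigl(1-\frac1p\Bigr)^{-1}\ll\log Y.
\]
So the terms of \eqref{eq:reduced} other than the sum over $\cB'$ are $O(\varphi_j\log Y)$ outside a set of measure $O(\varphi_j^{-2})$.

The sum over $\cB'$ stays close to its mean. Indeed, the weights $w_h=\one_{\cB'}(h)/(2Lh)$ are diffuse, and $G^*$ has Lipschitz constant at most $2\pi M\sqrt N$. Apply Lemma~\ref{lem:diffuse} with $u_h=G^*-\int G^*$. It shows that $\sum_{h\in\cB'}G^*(hx)/h$ has variance
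\[
 \ll L^2\Bigl(\frac{\log M}{Y_1}+M^{-2}\Bigr)\ll j^{-2}.
\]
By \eqref{eq:bad}, its mean is $O(\log Y\log L)=O(\varphi_j\log Y)$. Altogether,
\[
 \Delta(x)\ll\varphi_j\log Y_1\ll\varphi_j\log\log\lambda_{2^j}
\]
outside a set of measure $O(j^{-2}+\varphi_j^{-2})$. The Borel--Cantelli lemma now gives \eqref{eq:disc1}.
\end{proof}

\end{document}
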